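\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\gc}{g_{\mathcal C}}
\newcommand{\Ro}{\mathring R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newenvironment{state}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newenvironment{pf}[1]{\par\noindent{\bf #1}\ }{\hfill$\square$\par\medskip}

\title{Stable Cauchy horizons in vacuum, and the failure of\\
strong cosmic censorship in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent For infinitely many $d$ we construct an open set of smooth initial data for the $(d+1)$-dimensional equations $\Ric(g)=0$ whose maximal developments extend across a Cauchy horizon with a metric of class $C^{[d/2]-3}$. The data may be closed or asymptotically flat, and no symmetry is imposed. Hence the $C^2$ formulation of strong cosmic censorship is false in these dimensions.

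\noindent The horizon is the future light cone of a locally naked singularity, at which an asymptotically conical Ricci-flat manifold shrinks to its cone. We find such a manifold for which this collapse is stable.
\end{abstract}

\section*{Introduction}

We construct, in infinitely many dimensions, an open set of smooth vacuum initial data each of which forms a curvature singularity whose future light cone is a regular Cauchy horizon. The cosmological constant is zero and the perturbations are arbitrary. The theorem is stated in \S1.

Penrose's strong cosmic censorship conjecture \cite{Pen79}, in its usual formulation, asserts that the maximal development of generic closed or asymptotically flat data has no $C^2$ extension; see \cite{VdM25}. Our examples disprove this in high dimensions, and likewise the $C^k$ formulation for every finite $k$. The dimension is large and we have not estimated it. Nothing is claimed in dimension $3+1$. We also do not claim that the extensions are $C^\infty$ or vacuum, or that the singularity is visible from infinity.

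The mechanism is as follows. If a Ricci-flat manifold approaches its cone at the rate $r^{-\mu}$, then a copy of size $\lambda$ looks from outside like the cone plus $\lambda^\mu$ times a linear mode. The coefficient of this mode is governed by a wave equation, so it can cross zero transversally, which is an open condition. This gives $\lambda\sim|t|^{1/\mu}$, and the picture is consistent ($\lambda\ll|t|$) exactly when $\mu<1$. We find a cone with $\mu<1$ and no other unstable mode, and prove that the picture is correct.

In \S3 the main theorem is deduced from a stability theorem for the past of the singularity. The Ricci-flat manifold is described in \S2 and constructed in \S4. The stability theorem is proved in \S7, using the approximate solutions of \S5 and the estimates of \S6.

Blow-up of this kind goes back to Herrero and Vel\'azquez \cite{HV94}. See \cite{Col18} for wave equations, \cite{Sto19} for Ricci flow, and \cite{Bie15} for a parabolic problem where it is generic. A continuity method closed by a Liouville theorem, for solutions whose slices are small copies of a strictly stable smoothing of a cone, is used for minimal hypersurfaces by Simon \cite{Sim23}. Our cone is built on an Einstein metric of Jensen \cite{Jen73}, and we use the Lyapunov function of B\"ohm \cite{Boh99}.

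As to earlier work on the conjecture, $C^2$ censorship holds in some symmetry classes, such as the $T^3$-Gowdy class \cite{Rin09}. Near Kerr the Cauchy horizon persists with a continuous metric \cite{DL25}, but is generically singular \cite{LS26,Ope26}. Christodoulou's naked singularities for a scalar field \cite{Chr94} give vacuum examples in higher dimensions \cite{AZ18}, and vacuum examples in dimension $3+1$ are constructed in \cite{RS23,Shl22}. These have data of limited regularity. In spherical symmetry the scalar field examples are unstable under rough perturbations \cite{Chr99} and stable in a H\"older class \cite{Zhe26}. Generic naked singularities in higher dimensional vacuum have been observed numerically \cite{LP10}.

\section{Notation and Statement of Main Theorem}

A \emph{vacuum data set} $(M,\gamma,k)$ is a smooth solution of the constraints
\[
R(\gamma)=|k|^2-(\tr k)^2,\qquad \dv k=d\tr k
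\]
on a connected $d$-manifold. Its \emph{maximal development} is the maximal globally hyperbolic solution of $\Ric(g)=0$ with these data \cite{CG69}. A $C^j$ \emph{extension} is an isometric embedding of the development onto a proper open subset of a connected $(d+1)$-manifold with a $C^j$ Lorentzian metric. We write $n=d-1$ and $|\Rm|^2=R_{abcd}R^{abcd}$.

\begin{state}{1.1 Theorem.}
For infinitely many $d$ there are vacuum data $(\gamma_*,k_*)$ on a compact $d$-manifold $\Omega$ with boundary, an integer $m$, and numbers $\eta>0$ and $\mu\in(\frac9{10},1)$, with the following properties.

\emph{(i)} $(\Omega,\gamma_*,k_*)$ is contained in a closed vacuum data set. It is also contained in a complete asymptotically flat vacuum data set with one end.

\emph{(ii)} Let $(M,\gamma,k)$ be any vacuum data set with $\Omega\subset M$ and $\|(\gamma,k)-(\gamma_*,k_*)\|_{C^m(\Omega)}<\eta$. Then its maximal development has a $C^{[d/2]-3}$ extension to the future, across a null hypersurface $\cH$. Along each generator of $\cH$, followed to the past, $|\Rm|^2\to\infty$.

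\emph{(iii)} This development contains a timelike curve of finite length along which $|\Rm|^2$ is comparable to $s^{-4/\mu}$, where $s$ is the remaining proper time.
\end{state}

\noindent{\bf Note:} The hypothesis in (ii) is open in $C^m_{\rm loc}$. So, on the manifolds in (i), data with $C^2$ inextendible development are not dense.

\section{The Shrinking Model and the Reduced Equations}

For a Ricci-flat manifold $(X,\gamma)$ let $L=\nabla^*\nabla-2\Ro$. Here $\langle\Ro h,h\rangle=\sum\sec_{ij}h_ih_j$ in an eigenbasis of $h$. We let $L$ act on all symmetric 2-tensors of $\R\times X$, including those with $dt$ components. Norms are taken with $dt^2+\gamma$, and $\|\cdot\|$ is the $L^2(X)$ norm. On a cone $\gamma_0=dr^2+r^2\gamma_\Sigma$ the operator is
\[
L_0=-\nabla_r^2-nr^{-1}\nabla_r+r^{-2}T,
\]
with $T$ self-adjoint on $\Sigma$. A tensor has \emph{degree} $l$ if it is $r^l$ times a radially parallel tensor. The number $l$ is an \emph{indicial root} if $l(l+d-2)$ is an eigenvalue of $T$.

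Given a length scale function $\vr$, we write $h=O(\phi)$ if $h$, and every tensor obtained from it by applying $\vr\nabla$ and $t\partial_t$, is bounded by a multiple of $\phi$. In the next statement $\vr=1+\rho$.

\begin{state}{2.1 Proposition.}
For infinitely many $d$ there is a complete Ricci-flat $d$-manifold $(X,\gamma_1)$ as follows.

\emph{(a)} A compact group $G$ acts isometrically, with cohomogeneity one, on a vector bundle $\widetilde X$ of rank $\ge3$, and $X=\widetilde X/\Gamma$ for a finite, freely acting $\Gamma\subset G$. If $\rho$ is the distance to the zero section, the level sets of $\rho$ have principal curvatures $\ge c\rho/(1+\rho^2)$, $c>0$. Every $G$-invariant $1$-form is a multiple of $d\rho$.

\emph{(b)} $\gamma_1=\gamma_0+O(\vr^{-\delta})$ at infinity, for some $\delta>0$ and a cone $\gamma_0$ whose curvature vanishes nowhere.

\emph{(c)} $\|\nabla h\|^2+\|h/\vr\|^2\le C\langle Lh,h\rangle$ for compactly supported $h$.

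\emph{(d)} The indicial roots are real, and those in $[1-\frac d2,\frac12]$ are $-\mu$ and $0$, where $\frac9{10}<\mu<1$. The solutions of $L_0h=0$ of degree $-\mu$ form a line. Those of degree $0$ are spanned by $dt^2$ and $\gamma_0$.
\end{state}

The proof is in \S4. A tensor on $X$ is called \emph{invariant} if its lift is $G$-invariant.

By \cite{LM85}, $L$ is Fredholm between weighted spaces when the weight is not an indicial root. By (d), a solution of $Lh=0$ decaying faster than $\vr^{-\mu}$ is $O(\vr^{2-d+\mu})$, and then it vanishes by (c). This and duality give two facts. First,
\[
\text{$L:O(\vr^l)\to O(\vr^{l-2})$ has a bounded right inverse if $l>-\mu$ is not an indicial root.}\tag*{2.2}
\]
By averaging we may assume that this inverse preserves invariance. Second, for $1<s<\infty$, $1\le\nu\le d/2$ and compactly supported $h$,
\[
\|h\|_{2,s,\nu}\le C\|Lh\|_{0,s,\nu+2},\qquad
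\|h\|^s_{j,s,\nu}=\sum_{i\le j}\int|\vr^{\nu+i}\nabla^ih|^s\vr^{-d}.\tag*{2.3}
\]

Let $V(\rho)$ be the volume of a level set. Define $u(\rho)$ by $u(0)=0$ and $u'=d\,V^{-1}\int_0^\rho V$, so that $\Delta u=d$. Ricci-flatness makes $\log V$ concave, so $u''\ge0$. With (a) this shows that $u$ is convex. The tensor $\psi=\gamma_1-\nabla^2u$ is trace-free and divergence-free, and $L\psi=0$.

Define $r$ by $(\nabla u)r=r$ and $r/\rho\to1$ at infinity, with $r=0$ on the zero section. We use $r$ to identify $\{r>0\}$ with the cone. Dilations of $r$ are given by the flow of $\nabla u$, so they are diffeomorphisms of $X$. Let $\gamma_\lambda$ and $\psi_\lambda$ be $\lambda^2$ times the pullbacks of $\gamma_1$ and $\psi$ under $r\mapsto r/\lambda$. From now on $\vr=\lambda+r$. Then 2.2 and 2.3 hold for $\gamma_\lambda$ uniformly in $\lambda$, and
\begin{gather*}
\lambda\partial_\lambda\gamma_\lambda=2\psi_\lambda\le2\gamma_\lambda,\qquad \psi_\lambda=O((\lambda/\vr)^\mu),\tag*{2.4}\\
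\gamma_\lambda=\gamma_0+\lambda^\mu\Psi+\lambda^{2\mu}\Psi_2+O((\lambda/r)^{3\mu})\quad\text{for }r\ge\lambda,\tag*{2.5}
\end{gather*}
where $\Psi\ne0$ and $\Psi_2$ have degrees $-\mu$ and $-2\mu$.

To see the expansion, note that $L_0\psi=(L_0-L)\psi$ turns an expansion of $\gamma_1$ into one of $\psi$ with a remainder smaller by a fixed power of $r$. Integrating the identity in 2.4 from $\lambda=0$ returns the improvement to $\gamma_1$. The only indicial root met is $-\mu$. If $\Psi$ vanished then $\psi$ would decay faster than $r^{-\mu}$, so $\psi=0$. This is impossible, since $\psi=\gamma_1$ tangentially to the zero section.

Our model is
\[
g_0=-dt^2+\gamma_{\lambda(t)},\qquad\lambda(t)=|t|^{1/\mu},\qquad\e(t)=\lambda(t)/|t|,\qquad t<0.
\]
Note that $\e^\mu=|t|^{1-\mu}\to0$. We put $\gc=-dt^2+\gamma_0$ and $D=(\partial_t,\nabla)$, and write $L_t$ for the operator of $\gamma_{\lambda(t)}$. To \emph{rescale at} $t_*$ means to dilate $(t,r)$ and all lengths by $|t_*|^{-1}$. Then $t_*$ becomes $-1$, and $\lambda(t)=\e(t_*)|t|^{1/\mu}$.

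For a torsion-free connection $\hat\nabla$ put $W=\tr_g(\nabla^g-\hat\nabla)$. The \emph{reduced equations}
\[
\Ric(g)-\tfrac12\mathcal L_Wg=0\tag*{2.6}
\]
are quasilinear wave equations with scalar principal part. Vacuum data, with any lapse and shift, give Cauchy data for 2.6 with $W=0$. Then $W=0$, and so $\Ric(g)=0$, throughout the domain of dependence.

\section{Proof of the Main Theorem}

We need the following theorem, which is proved in \S7.

\begin{state}{3.1 Theorem.}
There is an integer $m$ such that, for each $t_0<0$ close to $0$, there are $\eta>0$ and invariant vacuum data $(\gamma_*,k_*)$ on $\Omega=\{r\le30|t_0|\}$ as follows. After rescaling at $t_0$, these data converge smoothly to $(\gamma_0,0)$ on $\{r\ge1\}$ as $t_0\to0$.

Let smooth vacuum data on $\Omega$ be $\eta$-close to them in $C^m$. Then, up to a constant factor, their development contains a region $\{t_0'\le t<0,\ r\le20|t|\}$, with base in $\Omega$, on which
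\[
|\vr^iD^i(g-g_0)|\le C\e(t)^{3/2}.\tag*{$(\ddag)$}
\]
This holds for $i\le2$, and for $i\le5d$ where $r\ge|t|$. For $t\ge t_0/2$ we have $W=0$, with $\hat\nabla$ the connection of a metric $\bar g=g_0+O(\e^{3/2})$.
\end{state}

The next lemma carries the solution up to the future light cone of the singularity.

\begin{state}{3.2 Lemma.}
Let $\hat\nabla$ be the connection of $\gc$. Let $g=\gc+h$ have smooth Cauchy data for \emph{2.6} on $\{t=0,\ r>0\}$, with
\[
\sum_{i\le3d}\int|r^iD^ih|^2r^{-d}\le\eta_0^2.
\]
If $\eta_0$ is small, the solution exists on a region $\{t\ge0,\ r>t(1+\Phi(\log t,\theta))\}$, $\theta\in\Sigma$, which has $\{t=0\}$ as a Cauchy surface. Its future boundary $\cH$ is null. Both $\Phi$ and $h$ are small and of class $C^{[d/2]-3}$ up to $\cH$. For $i\le2$, $t^iD^ih\to0$ on $\cH$ as $t\to0$.
\end{state}

\begin{pf}{Proof:}
Put $\tau=\log t$ and $x=r/t-1$, and use radially parallel frames. The linearized operator, multiplied by $t^2$, is
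\[
-\partial_\tau^2+2(1+x)\partial_\tau\partial_x-x(2+x)\partial_x^2+\partial_\tau+\Bigl(\frac n{1+x}-2-2x\Bigr)\partial_x-\frac{T}{(1+x)^2}.\tag{1}
\]
We choose $\delta>0$ small and then $\eta_0$ small. On $\{x\ge\delta/2\}$ we apply Cauchy stability on each dyadic range of $r$. This gives the solution there, and on $\{\delta/2\le x\le1\}$ its $H^{3d}$ norm in $(\tau,x,\theta)$ is at most $C_\delta\eta_0$.

Suppose first that the data vanish near $r=0$. Then $\{x=0\}$ is null for small $t$. Let $\cH=\{x=\Phi(\tau,\theta)\}$ be its continuation by null geodesics, and put $\sigma=x-\Phi$ and $j=[n/2]-1$. Write $\partial$ for derivatives in the coordinates $(\tau,x,\theta)$, covariant along $\Sigma$. Assume that the solution is smooth up to $\cH$ for $\tau\le\tau_*$, and that
\[
\|\Phi\|_{H^{d+2}}+\sup_{0\le\sigma\le\delta}\ \sum_{i<j}\|\partial^ih\|_{H^d}\le\eta_0^{1/2}.\tag{2}
\]
The norms are taken in $(\tau,\theta)$, $\tau\le\tau_*$, at fixed $\sigma$. We will improve the right side to $C_\delta\eta_0$. Since (2) bounds $h$ and $\Phi$ in $C^2$, smoothness persists, and we can solve past $\tau_*$ after extending the Cauchy data across $\cH$. So the improved bound will hold for all $\tau_*$.

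Let $U=(\partial^ih)_{i\le j}$. Differentiating the equation gives a wave system for $U$ with the same principal part. It is linear in $U$, with coefficients controlled by (2). By (1), each commutation with $\partial_x$ lowers the coefficient of $\partial_x$ at $x=0$ by $2$.

Now change to the coordinates $s=-\log\sigma$ and $y=(\tau,\theta)$. Since $\cH$ is null, the coefficient of $\partial_\sigma^2$ vanishes at $\sigma=0$, so it equals $-2\sigma(1+o(1))$. Here $o(1)$ means small in $H^d+C^d$ when $\delta$ and $\eta_0$ are small. Dividing by this coefficient, we obtain
\begin{gather*}
\partial_s^2U+Y\partial_sU+b\,\partial_sU=\sigma\,a\cdot\partial_y^2U+\sigma\,c\cdot(\partial_yU,U),\tag{3}\\
Y=\partial_\tau+o(1)\partial_y,\qquad a\cdot\partial_y^2=\tfrac12(\Delta_\Sigma-\partial_\tau^2)+o(1)\partial_y^2.
\end{gather*}
The coefficient $c$ is bounded. Up to $o(1)$, the matrix $b$ is diagonal with entries $\frac n2-i\ge1$, where $i$ counts the $x$-derivatives. Also $|\partial_sY|+|\partial_sa|\le C\sigma$.

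Put $P=\partial_sU$ and $Q=P+YU$. For a large constant $\Lambda$, chosen before $\delta$, let
\[
E=\int\Lambda|P|^2+|Q|^2+(\Lambda+1)\sigma\,a(\partial_yU,\partial_yU)+|U|^2.
\]
This is comparable to $\int|P|^2+|Q|^2+\sigma|\partial_yU|^2+|U|^2$. Multiply (3) by $\Lambda P+Q$ and integrate by parts. The vector field $(\Lambda+1)\partial_s+Y$ is future timelike, so the flux through $\tau=\tau_*$ has the good sign. The term from differentiating $\sigma a$ is at most $C\sigma E$. Hence
\[
\partial_sE\le\int\bigl(-2\Lambda\langle bP,P\rangle-2\langle bP,Q\rangle+2\langle U,P\rangle\bigr)+o(1)E\le\tfrac12E.
\]
Commuting with up to $d$ derivatives $\partial_y$ adds errors bounded by $o(1)\|P\|_{H^d}+C\sigma\|U\|_{H^{d+1}}$, which are absorbed. Thus $\|U\|_{H^d}\le C_\delta\eta_0\sigma^{-1/2}$. Integrating in $\sigma$ improves the second term in (2).

The condition that $\cH$ is null has the form
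\[
\partial_\tau\Phi+\Phi=F(\Phi,\nabla_\Sigma\Phi,h|_{\cH}),
\]
where $F$ is smooth and $F(\Phi,\xi,0)=O(|\xi|^2)$. By the chain rule and the bounds on $\partial^ih$ for $i\le2$, we have $\|h|_{\cH}\|_{H^{d+2}}\le C_\delta\eta_0$. The energy estimate for this damped first order equation gives $\|\Phi\|_{H^{d+2}}\le C_\delta\eta_0$. So (2) is improved.

For general data we cut off near $r=0$ and pass to a limit. The regularity up to $\cH$ and the decay as $\tau\to-\infty$ follow from these bounds by Sobolev embedding. Smoothness off $\cH$ propagates from the data. Finally, $\sigma t^{1/2}$ has timelike gradient in $\{0<\sigma\le\delta\}$. So a past-directed causal curve leaves this layer at some $t>0$. After that $r-(1+\delta/4)t$ increases along it, and it reaches $\{t=0,\ r>0\}$.
\end{pf}

\begin{pf}{Proof of 1.1(ii) and (iii):}
Take $g$ from 3.1. By $(\ddag)$, $\lambda^4|\Rm(g)|^2$ tends along the zero section to the value of $|\Rm(\gamma_1)|^2$ there. This value is positive, since 2.1(a) makes the mixed sectional curvatures negative. This proves (iii).

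Modify $\hat\nabla$ in $\{r\ge12|t|\}$ so that it is the connection of $\gc$ for $r\ge15|t|$ and for $t\ge0$. On the spacelike cone $\{r=10|t|,\ t<0\}$ we have $|r^iD^i(g-\gc)|\le Cr^{1-\mu}$ for $i\le5d$. The difference between $\hat\nabla$ and the connection of $\gc$ is $O(r^{-\mu})$. Cauchy stability on dyadic ranges of $r$ therefore continues $g$ to $\{t\le0,\ r\ge10|t|\}$ for small $r>0$, with the same bound for $i\le3d$.

After a cutoff in $r\ge r_0$, with $r_0$ small, Lemma 3.2 applies. Let $\cD$ be the union of $\{t_0'\le t<0,\ r<10|t|\}$ and the part of the two new regions where $r+2t<r_0$. It is globally hyperbolic, with Cauchy surface in $\Omega$, and $W=0$ on it. So $\cD$ embeds in the maximal development $\mathcal M$. By 3.2 and 2.1(b), $|\Rm|^2$ is comparable to $t^{-4}$ on $\cH$ for small $t$.

Take a small coordinate ball $B$ about a point of $\cH$ with $r+2t<r_0$. Extend $g$ to $B$ as a $C^{[d/2]-3}$ metric, and glue $B$ to $\mathcal M$ along $B\cap\cD$. It remains to check that the result is Hausdorff.

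If it is not, some sequence $z_i\in B\cap\cD$ converges both in $\mathcal M$ and to a point $z\in\cH$. By global hyperbolicity, the sets $J^-(z_i)\cap\cD$ lie in one compact subset of $\mathcal M$, on which $|\Rm|^2$ is bounded. But suitable past null geodesics from $z_i$ converge to the generator through $z$, on which $|\Rm|^2$ is unbounded. This is a contradiction.
\end{pf}

\begin{pf}{Proof of 1.1(i):}
We continue the rescaled invariant data outward, with $\rho$ now denoting arclength. Let $A$, $H$ and $S$ be the shape operator, mean curvature and scalar curvature of the orbits. Write $k=k_0\,d\rho^2+k_1$ and $\tau=\tr k_1$. The constraints are
\[
\tau'=Hk_0-\langle A,k_1\rangle,\qquad 2H'=S-H^2-|A|^2-|k_1|^2+\tau^2+2k_0\tau.
\]
While $H>0$ we may prescribe $k_1$ and the trace-free part $\mathring A$. The first equation gives $k_0$, and the second is then an ODE for $H$. Over a unit interval we cut $k_1$ off to zero. Afterwards we let $\mathring A$ be nonzero for a while and then zero. For $t_0$ near $0$ the solution stays near the cone, so $H$ and $S$ stay positive.

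Now $k=0$, and the metric is a warped product $d\rho^2+f^2\gamma'$, where $\gamma'$ has constant scalar curvature $S'>0$. Take $k=\chi(\rho)e$, with $e$ a fixed invariant, tangential, trace-free endomorphism of norm one. The constraints reduce to
\[
2nff''+n(n-1)f'^2=S'-\chi^2f^2.
\]
Raise $\chi$ smoothly from zero until $f''<0$ and $0<n(n-1)f'^2<S'$. Then continue $f$ concavely to a constant, and define $\chi>0$ by the equation. The data now have a product end, and their double is closed.

For the asymptotically flat case we use the time-symmetric gluing theorem of \cite{CIP05}: given two scalar-flat domains on which $\nabla^2\phi=\phi\Ric$ has no nonzero solution, their connected sum has a scalar-flat metric which is unchanged outside those domains. A metric admitting such a $\phi$ is real analytic \cite{Chru05}.

Our collar with $k=0$ is not analytic, because $\mathring A$ vanishes on an open part of it but not identically. For the second domain, perturb the Euclidean metric slightly in a ball so that its Weyl tensor is not identically zero, and make it scalar-flat by a conformal factor tending to $1$. This metric is asymptotically flat. It is not analytic on a larger ball, because its Weyl tensor has compact support. Gluing these two domains completes the proof.
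\end{pf}

\section{A Ricci-Flat Manifold with One Slow Mode}

Here we prove 2.1. In this section $o(1)$ refers to $N=2^j\to\infty$, and constants are independent of $N$.

\medskip\noindent{\bf The group.}
Let $\mathcal P\subset O(N)$ be the group generated by the $j$-fold tensor products of the real Pauli matrices. Its normalizer $\Gamma_1$ is the real Clifford group. It is finite, it lies in $SO(N)$ for $j\ge3$, and $\Gamma_1/\mathcal P=O^+_{2j}(\mathbb F_2)$; see \cite{NRS01}. We need two known properties:
\[
\begin{gathered}
\operatorname{rank}(g-1)\ge N/4\ \text{ for }1\ne g\in\Gamma_1,\\
\text{every $\Gamma_1$-invariant tensor of order $\le7$ is $O(N)$-invariant.}
\end{gathered}\tag*{4.1}
\]
For the first, if $g\ne\pm1$ then $g$ has a nontrivial commutator $c$ with an element of $\mathcal P$. Since $c\in\mathcal P$, we have $N/2\le\operatorname{rank}(c-1)\le2\operatorname{rank}(g-1)$.

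For the second, $-1\in\Gamma_1$, so it is enough to consider order $6$. The $\mathcal P$-invariants have the basis $P_a\otimes P_b\otimes P_{a+b}$, where $a,b\in\mathbb F_2^{2j}$ index the Pauli matrices. The group $\Gamma_1$ permutes these up to sign. By Witt's theorem there are $1+6+8=15$ orbits. The $15$ pairings of six indices are independent, so they span the invariants.

Only $O(j^2)$ primes divide $|\Gamma_1|$. By the prime number theorem we can choose $q>3N/4$, with $q/N\to3/4$, so that $q/2$ is a prime not dividing $|\Gamma_1|$. Let $\Gamma_2\subset SO(q)$ be the Heisenberg group of order $(q/2)^3$, acting on $\mathbb C^{q/2}=\R^q$. Its order is odd, so this action is irreducible over $\R$. Put $p=N-1-q$ and
\begin{gather*}
\widetilde X=SO(N)\times_{SO(p+1)}\R^{p+1},\qquad\widetilde\Sigma=SO(N)/SO(p),\\
G=SO(N)\times SO(q),\qquad\Gamma=\Gamma_1\times\Gamma_2,
\end{gather*}
where $SO(q)$ acts on the right.

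Suppose $(g_1,g_2)\in\Gamma$ fixes a point of $SO(N)/SO(p+1)$. Then $g_1$ is conjugate to an element of $SO(p+1)\times\{g_2\}$. The orders are coprime, so $g_2=1$. Then $\operatorname{rank}(g_1-1)\le p+1<N/4$, so $g_1=1$. Thus $\Gamma$ acts freely on $\widetilde X$.

\medskip\noindent{\bf Invariant metrics.}
Write $\R^N=\R^p\oplus\R\oplus\R^q$. The tangent space $\mathfrak m$ of $\widetilde\Sigma$ is the sum of the inequivalent nontrivial irreducible $SO(p)\times SO(q)$-modules
\[
\mathfrak m_1=\R^p\wedge\R,\quad\mathfrak m_2=\R\wedge\R^q,\quad\mathfrak m_3=\Lambda^2\R^q,\quad\mathfrak m_4=\R^p\wedge\R^q,
\]
of dimensions $d_i$. In particular $\widetilde\Sigma$ has no invariant $1$-form. Give $e_a\wedge e_b\in\mathfrak m_i$ the squared length $Nx_i$, and write $(x_1,x_2,x_3,x_4)=w\,(x,y,z,1)$. By the standard formula for homogeneous metrics, the Ricci eigenvalues are $R_i/w$, where
\begin{align*}
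NR_1&=\frac{p-1}x+q\,\frac{x^2-(y-1)^2}{2xy},&
NR_2&=p\,\frac{y^2-(x-1)^2}{2xy}+(q-1)\frac{2y-z}{2y^2},\\
NR_3&=\frac{pz}2+\frac z{2y^2}+\frac{q-2}{2z},&
NR_4&=p-1+\frac{1-(x-y)^2}{2xy}+(q-1)\frac{2-z}2.
\end{align*}
Let $F_i=R_i-R_4$ for $i\le3$. These vanish at Jensen's metric $(x,y,z)=(1,\sigma,\sigma)$, where $\sigma$ is the larger root of $(N-1)\sigma^2-2(N-2)\sigma+q-1=0$. There $\sigma\to\frac32$, $R_i\to\frac7{16}$, and
\[
\frac{\partial(F_1,F_2,F_3)}{\partial(\log x,\log y,\log z)}\to\frac1{16}\begin{pmatrix}1&-9&9\\-3&3&5\\0&0&8\end{pmatrix},\quad\text{with eigenvalues }\frac{1\pm\sqrt7}8,\ \frac12.\tag*{4.2}
\]

\begin{pf}{Proof of 2.1(a) and (b):}
Let the $x_i$ depend on $\rho$. Put $a_i=x_i'/(2x_i)$, $H=\sum d_ia_i=V'/V$, $|A|^2=\sum d_ia_i^2$ and $S=\sum d_iR_i/w$. The Ricci-flat equations are
\[
(Va_i)'=VR_i/w,\qquad H^2-|A|^2=S,\qquad\text{and hence }H'=-|A|^2.\tag{1}
\]

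\emph{Solutions near $\rho=0$.} Put $\xi=x^{-1}\log y$. The functions $xR_1,R_2,R_3,R_4$ are smooth in $(x,\xi,z)$ up to $x=0$, and converge smoothly as $N\to\infty$. At $x=0$ we have $NxF_1=p-1$ and $NF_2=(p+1)\xi$. So $2F_2-2\xi xF_1=4\xi/N+xJ$ with $J$ smooth, and (1) gives
\[
\frac w{xV}(x^2V\xi')'=xJ+4\xi\Bigl(\frac1N-x_1(a_1-a_4)^2\Bigr).\tag{2}
\]
In the unknowns $\log(Nx_1/\rho^2)$, $\log w$, $\log z$, $\xi$ the system has a regular singular point at $\rho=0$. Its linearization there is triangular, with exponents $(-1,2-2p)$, $(0,1-p)$, $(0,1-p)$ and $(0,-3-p)$. None is positive. So each value of $(\xi,z)(0)$, with $w(0)=1$, determines an even analytic solution, which depends continuously on that value. It defines a smooth metric near the zero section. The second equation of (1) follows from the Bianchi identity, as in \cite{EW00}.

\emph{The limit $N\to\infty$.} Suppose $(x,\xi,z)$ stays in a fixed compact set on which $xR_1,R_2,R_3,R_4\ge c>0$. Then all $a_i>0$, and
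\[
\frac{d\log x_i}{d\log x_1}=\frac{a_i}{a_1}=\langle R_i/R_1\rangle,\tag{3}
\]
where $\langle\cdot\rangle$ is the mean over $[0,\rho]$ for the measure $d(Va_1)$.

Since $H\ge pa_1$, the function $U=Nx_1a_1^2$ satisfies $U(0)=1$ and $U'\le2Na_1(C-(p-1)U/N)$. So $U\le C$, and
\[
\frac{d\log(Va_1)}{d\log x_1}=\frac{NxR_1}{2U}\ge cN.
\]
Thus the mean is concentrated, with exponential tails, within $C/N$ of the current value of $\log x_1$.

On bounded ranges of $x_1$, (3) gives $a_i\le Cxa_1$ for $i\ge2$. The second equation of (1) then gives $|U-1|\le CNx$ when $Nx\le1$. So the last term of (2) is at most $C\min(x,1/N)$ in absolute value, and integrating (2) gives $|d\xi/dx_1|\le C$. It follows from (2) and (3) that $(w,\xi,z)$ converges to the solution of the limiting system
\[
\frac d{d\vartheta}(\log x,\log y,\log z,\log w)=(F_1,F_2,F_3,R_4).\tag{4}
\]
The convergence is uniform for bounded $x_1$ and in the initial value. Written for $(w,\xi,z)$ as functions of $x_1$, (4) is regular at $x_1=0$.

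\emph{A connecting orbit of} (4). The plane $z=\frac32$ is invariant. Consider in it the triangle with vertices $(x,y)=(0,1)$, $(\frac12,1)$ and $(1,\frac32)$. On its open sides,
\begin{align*}
y=1+\tfrac x2:&\quad16xF_1=\tfrac2y(3-2y)(3-y)>0,\quad16(yF_2-\tfrac12xF_1)=\tfrac6y(3-2y)(y-1)>0,\\
y=1:&\quad16F_2=-2x<0,\\
y=x+\tfrac12:&\quad16(xF_1-yF_2)=\tfrac9{2y}+\tfrac3{2x}-\tfrac92>0.
\end{align*}
So the triangle is backward invariant. Also $F_1>0$ inside it, because $F_1$ decreases in $y$ there. By 4.2, the stable curve of the rest point $(1,\frac32)$ has slope $(2\sqrt7-1)/6\in(\frac12,1)$. One branch therefore lies in the triangle and comes from $(0,1)$, with $0\le\xi\le\frac12$. The functions $xR_1,R_2,R_3,R_4$ are positive on its closure.

\emph{Shooting.} Take coordinates $(\zeta_-,\zeta_+)\in\R\times\R^2$, linear in the logarithms and centred at Jensen's metric, which diagonalize the matrix in 4.2. Fix a small box $|\zeta_\pm|\le\delta$.

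On $|\zeta_+|=\delta$, (1) gives $(V(|\zeta_+|^2)')'>0$. So a solution that reaches this face from inside crosses it transversally. For large $N$, (3) shows that $|\zeta_-|$ decreases near the other two faces. Hence the exit point lies on $|\zeta_+|=\delta$ and depends continuously on the solution.

Take a small disc of initial values $(\xi,z)(0)$ around that of the connecting orbit. Under (4) it enters the box transversally to that orbit, and the exit points of its boundary wind once around $\zeta_+=0$. The same holds for (1) when $N$ is large. Since a disc does not retract onto its boundary, some solution stays in the box forever.

Along this solution the scale-invariant quantity $V^{1/n}H$ has derivative $-V^{1/n}|\mathring A|^2$. So its limit set consists of cones over Einstein metrics in the box, and Jensen's is the only such metric. By 4.2 this rest point of the scale-invariant system is hyperbolic, so the convergence has a power rate. The cone is homogeneous over a link that is not a space form, so its curvature vanishes nowhere. This proves (b). Finally $a_i>0$, $a_i\sim1/\rho$ at infinity, and $a_i\ge c\rho$ near $0$ by (1). This proves (a).
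\end{pf}

\begin{pf}{Proof of 2.1(c):}
Along the solution,
\[
H^2\ge S\ge c\,(N/x_1+N^2/w),\qquad a_i\le Ca_1\le CH/N,\qquad|A|^2\le CH^2/N.
\]
Let $E_a$ be the normalized elements $e_i\wedge e_j$ of $\mathfrak m$, and $\omega_a$ the Levi-Civita connection matrices of an orbit in this frame. The nonzero entries of $\omega$ and of the structure constants correspond to triples of indices. They are at most $C(Nx_1)^{-1/2}$ for the $pq$ triples involving $\mathfrak m_1$, and at most $C(Nw)^{-1/2}$ otherwise.

These 3-tensors therefore have norm at most $CH$. As maps from any one slot to the other two, they have operator norm at most $Cx_1^{-1/2}\le CHN^{-1/2}$. The orbit has curvature
\[
[\omega_a,\omega_b]-\omega_{[E_a,E_b]_{\mathfrak m}}-\operatorname{ad}[E_a,E_b]_{\mathfrak{so}(p)}.
\]
The last term has squared norm at most $C(N/x_1^2+N^2/w^2)$. So the curvature of the orbit has norm at most $CH^2N^{-1/2}$.

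The Gauss and Codazzi terms are at most $C|A|^2+C|\omega|\max a_i$. The radial curvatures are $Ha_i-a_i^2-R_i/w$. Each is at most $CH^2/N$ in absolute value, and their absolute values sum to at most $3H^2$. Thus $|\Rm(\gamma_1)|\le CH^2N^{-1/2}$.

Expanding $\int|\nabla_\rho h+\frac12Hh|^2\ge0$ gives
\[
\|\nabla h\|^2\ge\int(\tfrac14H^2+\tfrac12H')|h|^2\ge\tfrac15\int H^2|h|^2.
\]
For large $N$ this absorbs $2\Ro$. Since $H\ge c/\vr$, (c) follows.
\end{pf}

\begin{pf}{Proof of 2.1(d):}
We work first on $\widetilde\Sigma$ with Jensen's metric and $w=1$. Its Einstein constant is $E=\frac7{16}+o(1)$. The metric is also right invariant under $SO(q+1)$, and $\mathfrak m=\mathfrak p\oplus\mathfrak f$, with $\mathfrak p=\R^p\wedge\R^{q+1}$ and $\mathfrak f=\mathfrak{so}(q+1)$.

Tensors are $SO(p)$-equivariant functions on $SO(N)$, and $\nabla_a=E_a+\omega_a$. For a triple of type $\mathfrak{ppf}$, the squared entry of $\omega_a$ is $\sigma/(4N)$ if $E_a\in\mathfrak p$, and $(2-\sigma)^2/(4N\sigma)$ if $E_a\in\mathfrak f$. For type $\mathfrak{fff}$ it is $1/(4N\sigma)$. Summing,
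\[
\textstyle\sum_a\omega_a^*\omega_a=\frac5{16}+o(1)\text{ on }\mathfrak p,\qquad\sum_a\omega_a^*\omega_a=\frac7{16}+o(1)\text{ on }\mathfrak f.\tag{1}
\]
We split $\Gamma$-invariant tensors into left $SO(N)$-isotypic parts.

\emph{Nontrivial representations.} Let $C_N$, $C_p$, $C_{q+1}$ be the operators $-N^{-1}\sum(e_i\wedge e_j)^2$ for $SO(N)$ and its two subgroups. Then
\[
\textstyle-\sum E_a^2=C_N-C_p-(1-\sigma^{-1})C_{q+1}\ge\sigma^{-1}(C_N-C_p).
\]
On the highest weight $(\lambda_i)$, with $b=\sum|\lambda_i|$ boxes, $C_N=N^{-1}\sum|\lambda_i|(|\lambda_i|+N-2i)$. This is at least $b/2$, and equals $b+o(1)$ for bounded $b$. By 4.1, $b\ge8$. So either $C_N\ge9-o(1)$, or $b=8$ and $C_{q+1}\le6+o(1)$.

Let $h$ be a symmetric 2-tensor with $\|h\|=1$, and let $\theta\in[0,1]$ be the squared norm of its part with first slot in $\mathfrak p$. By equivariance, $\langle C_ph,h\rangle\le\theta/2+o(1)$. In both cases $\sum\|E_ah\|^2\ge6-\theta/2-o(1)$. With (1) we get
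\[
\textstyle\|\nabla h\|^2\ge\frac12\sum\|E_ah\|^2-\sum\|\omega_ah\|^2\ge(3-\frac\theta4)-(\frac74-\frac\theta2)-o(1).\tag{2}
\]
The same argument gives $\nabla^*\nabla\ge2$ on functions and $1$-forms.

For orthonormal $u,v$, the curvature formula of \cite[\S2]{GZ00} and O'Neill's formula give
\[
\sec(u,v)\ge\tfrac\sigma4|[u_{\mathfrak f},v_{\mathfrak f}]|^2+\tfrac\sigma2(3-2\sigma)\langle[u_{\mathfrak f},v_{\mathfrak f}],[u_{\mathfrak p},v_{\mathfrak p}]\rangle+(1-\tfrac34\sigma)|[u_{\mathfrak p},v_{\mathfrak p}]_{\mathfrak f}|^2,
\]
where the right side uses the bi-invariant metric $\sigma=1$. This is at least $-(\frac18+o(1))|[u_{\mathfrak p},v_{\mathfrak p}]_{\mathfrak f}|^2$. The last squared norm sums to $(q/N)|u_{\mathfrak p}|^2$ as $v$ runs over an orthonormal basis. Hence
\[
\textstyle\sum_v|\sec(u,v)|\le\frac7{16}+\frac3{16}|u_{\mathfrak p}|^2+o(1).
\]
Diagonalizing $h$ gives $2\langle\Ro h,h\rangle\le\frac78+\frac38\theta+o(1)$. By (2),
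\[
\nabla^*\nabla-2\Ro\ge\tfrac14-o(1)=(\tfrac47-o(1))E.
\]

\emph{Left invariant tensors.} The functions are constant. The $1$-forms lie in $\mathfrak f$, so on them $\nabla^*\nabla=E+o(1)$ by (1). The symmetric 2-tensors form the $SO(q+1)$-module $S^2\R^{q+1}\oplus S^2\mathfrak f$. Its trace-free part consists of one trivial module, two copies of $S^2_0\R^{q+1}$, and the modules of 4-forms and of Weyl tensors.

The last two have dimension at least $cN^4$. The equivariant operators $\Ro$ and $\sum\omega_a\otimes\omega_a$ have Hilbert--Schmidt norm at most $CN$, by the counting used for (c) with $x_1=w=1$. So they are $o(1)$ on these two modules, where therefore $\nabla^*\nabla-2\Ro=2E+o(1)$.

Since $\Gamma_2$ is irreducible on $\R^q$, its invariants in the remaining modules are exactly the trace-free $G$-invariant tensors. These form a 3-dimensional space and are divergence-free. On them $\nabla^*\nabla-2\Ro$ is twice the variation of the Ricci endomorphism. By 4.2 its eigenvalues are $\frac47(1\pm\sqrt7)E$ and $\frac{16}7E$, up to $o(1)$.

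\emph{The cone.} Rescale so that $E=n-1$. The connection of the cone differs from that of $\Sigma$ by the action of $E_a\wedge\partial_r$. Split trace-free spatial tensors into tangential tensors, tensors $dr\cdot\alpha$, and multiples of $dr^2-\gamma_\Sigma/n$. On these three pieces the added term contributes $2$, $n+3$ and $2n+2$ to $T$.

The cross terms couple adjacent pieces. Integrate by parts to put the derivative on the piece of lower tangential rank. They are then at most $C\|\nabla h\|\|h\|$. The curvature term acts on the first piece only, and differs from that of $\Sigma$ by a constant. Since $\Ro\le Cn$ on $\Sigma$, the cross terms change our lower bounds by $o(n)$.

The tensors $dt\cdot\alpha$ and $dt\,dr$ are treated in the same way, with contributions $1$ and $n$. On multiples of $dt^2$ and $\gamma_0$, $T$ is the Laplacian.

By the min-max principle, the eigenvalues of $T$ below $(\frac47-o(1))n$ are $0$, with eigenspace spanned by $dt^2$ and $\gamma_0$, and one simple eigenvalue $(\frac47(1-\sqrt7)+o(1))n$. So (d) holds, and $\mu\to\frac47(\sqrt7-1)=0.94\ldots$ as $N\to\infty$.
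\end{pf}

From now on $N$ is fixed, and constants may depend on it.

\section{Approximate Solutions and Initial Data}

\begin{state}{5.1 Lemma.}
For each $l$ there is an invariant metric $\bar g=g_0+O(\e^{2\mu})$, defined for $r\le100|t|$ and small $|t|$, with
\[
\vr^2\Ric(\bar g)=O\bigl(\e^{3\mu}(\vr/|t|)^l\bigr).\tag*{$(\ddag)$}
\]
\end{state}

\begin{pf}{Proof:}
Let $\beta h=\dv h-\frac12d\tr h$, for the static metric $-dt^2+\gamma_\lambda$ and $t$-independent $h$. The linearized Ricci tensor is $\frac12Lh+\operatorname{sym}\nabla\beta h$, and $\beta L=\nabla^*\nabla\beta$.

\emph{First correction.} By 2.4, $k=\frac12\partial_t\gamma_\lambda$ is trace-free and divergence-free. Hence
\[
\Ric(g_0)=-|k|^2dt^2+\partial_tk-2k\circ k.
\]
By 2.5 this is $F_0+O(|t|\vr^{-3\mu})$ for $r\ge\lambda$, where $F_0$ is independent of $t$ and has degree $-2\mu$. It has no mixed components, so the Bianchi identity gives $\beta F_0=0$ on the cone.

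By 2.1(d) we can solve $L_0h_0=-2F_0$ with $h_0$ of degree $2-2\mu$. Then $\beta h_0$ is harmonic of degree $1-2\mu$, so it vanishes. Add $h_0$ to $g_0$, cutting it off for $r\le2\lambda$. The new Ricci tensor is $O(|t|\vr^{-3\mu})$. This is $(\ddag)$ with $l=2-3\mu>-\mu$.

\emph{An auxiliary tensor.} We have $L(du^2-\frac2du\gamma_1)=O(\vr^{-\mu})$. By 2.2, a correction of lower order gives an invariant $h_*=O(\vr^2)$ with $Lh_*=0$. By 2.1(a), an invariant harmonic $1$-form on a tube about the zero section is a constant combination of $dt$ and $du$. The leading term of $h_*$ shows that $\beta h_*=(d+1-\frac2d)\,du$. We use the rescaled versions of $h_*$ and $u$ on $\gamma_\lambda$.

\emph{Induction.} Suppose $(\ddag)$ holds for some $l>-\mu$. After decreasing $l$ slightly we may assume that it is not an indicial root. Write $F=\Ric(\bar g)$ and $\phi=\e^{3\mu}(\vr/|t|)^l$. Cut off $F$ near the outer boundary, and use 2.2 at each time to solve $Lh=-2F$ with $h=O(\phi)$. The bounds for time derivatives follow by scaling.

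The Bianchi identity for $\bar g$ gives $\beta F=O(\phi\vr^{-2}|t|^{-1})$. By 2.2 again, where there is no cutoff,
\[
\beta h=c_0\,dt+c_1\,du+O(\phi/|t|).
\]
This forces $c_1\vr^2=O(\phi)$. So subtracting a multiple of $h_*$ makes $c_1=0$ and keeps $h=O(\phi)$.

Since $\nabla dt=0$, we obtain $\vr^2\Ric(\bar g+h)=O(\phi\vr/|t|)$. Indeed, every other term either contains a time derivative, or contains a factor $\bar g-g_0$ or a second factor $h$, and these are $O(\vr/|t|)$. Thus $l$ increases by one. Each of the finitely many steps shrinks the region, so we start from a larger one.
\end{pf}

\begin{state}{5.2 Lemma.}
Take $l\ge2$ in \emph{5.1} and rescale at $t_0$, with $|t_0|$ small. There are invariant vacuum data $(\gamma_*,k_*)$ on $\{r\le30\}$ as follows. Solve \emph{2.6} from these data, with the lapse, shift and connection of $\bar g$. Then $|D^i(g-\bar g)|\le C\e^{3\mu}$ at $t=-1$ for $i\le l$.
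\end{state}

\begin{pf}{Proof:}
The data $(\bar\gamma,\bar k)$ of $\bar g$ satisfy the constraints up to $O(\e^{3\mu}\vr^{l-2})$, and $\vr\bar k=O(\e^\mu)$. We seek $(e^\phi\bar\gamma,\bar k+\varphi\bar\gamma)$, with $\phi$ and $\varphi$ functions of $\rho$. In the variables $(\phi,\vr\varphi)$, the linearized constraints are a small perturbation of $-(d-1)(\Delta\phi,d\varphi)$.

Integration from $\rho=0$ inverts this operator on invariant data. The inverse takes $O(\vr^{l-2})$ to $O(\vr^l)\times O(\vr^{l-1})$, uniformly in $\e$. The contraction mapping principle gives a solution with $\phi$ and $\vr\varphi$ equal to $O(\e^{3\mu}\vr^l)$.

Then $g-\bar g$ and $\vr\,\partial_t(g-\bar g)$ obey the same bound at $t=-1$. By induction, 2.6 and 5.1 give $|D^i(g-\bar g)|\le C\e^{3\mu}\vr^{l-i}$.
\end{pf}

\section{Solutions Close to the Shrinking Model}

Geodesics of the zero section are trapped, so local energy decays only with a loss of derivatives. A weak form of decay is enough for us. Write
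\[
[v]_j=\sum_{i\le j}\vr^{i-j}|D^iv|.
\]

\begin{state}{6.1 Lemma.}
Let $\partial_t^2v+Lv=0$ on $\R\times(X,\gamma_1)$. Let $E_0=\|\partial_tv\|^2+\langle Lv,v\rangle$, and let $E_1$ be the same energy for $\partial_tv$. For each $\delta>0$ there is $C_\delta$ such that, for all $S>0$,
\[
\int_0^S\|\vr^{-\mu}[v]_1\|^2dt\le\delta SE_0+C_\delta(E_0+E_1).
\]
\end{state}

\begin{pf}{Proof:}
By 2.1(c) we may replace the weight $\vr^{-\mu}$ by the indicator function of $\{\rho\le R\}$. Split $v$ by the spectrum of $L$ at $\omega^{-2}$ and $\omega^2$, with $\omega$ large.

For the low part, 2.3 and 2.1(c) bound the local energy by $C\|Lv\|^2+C\|\nabla\partial_tv\|^2\le C\omega^{-2}E_0$.

For the middle part, we note that $L$ has no positive eigenvalue $e$. Indeed, lift an eigentensor to $\widetilde X$, take a $G$-isotypic component, and multiply by $V^{1/2}$. The result solves a finite system $U''+eU=O(\rho^{-2})U$, which has no nonzero $L^2$ solution. On the middle part the local energy is a compact quadratic form. So, by the RAGE theorem \cite[\S5.4]{CFKS87}, its time average tends to zero in norm.

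For the high part use the multiplier $\nabla_Yv+\frac12(\dv Y)v$, with $Y=\nabla\sqrt{1+\rho^2}$. By 2.1(a),
\[
\nabla Y(\nabla v,\nabla v)\ge c\vr^{-3}\bigl(|\nabla_\rho v|^2+\rho^2|\nabla^\top v|^2\bigr),
\]
where $\nabla^\top$ is the tangential derivative. The other bulk terms are bounded by $C\rho\vr^{-3}|v||\nabla^\top v|+C|v|^2$. Hence
\[
\int_0^S\!\!\int_{\rho\le4R}\bigl(|\nabla_\rho v|^2+\rho^2|\nabla v|^2\bigr)\le CI,\qquad I=E_0+\int_0^S\|v\|^2\le(1+S\omega^{-2})E_0.\tag{1}
\]
Apply the first inequality to $\partial_tv$, and use Hardy's inequality in $\rho$. For small $\eta$ this gives
\[
\int_0^S\!\!\int_{\rho\le\eta}|\partial_tv|^2\le C\eta^2(E_1+SE_0).\tag{2}
\]
For a cutoff $\zeta$, the multiplier $\zeta v$ gives $|\iint\zeta(|\partial_tv|^2-|\nabla v|^2)|\le C_\zeta I$. Take first $\zeta$ supported in $\{\eta/2\le\rho\le4R\}$. With (1) and (2) this bounds $\partial_tv$ on $\{\rho\le2R\}$. Then take $\zeta=1$ on $\{\rho\le R\}$. The integrated local energy is at most $C\eta^2(E_1+SE_0)+C_\eta I$. Choose $\eta$ small and then $\omega$ large.
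\end{pf}

Now let $\hat g=g_0+O(\e^{3/2})$, and let $\hat\nabla$ differ from the connection of $g_0$ by $O(\e^{3/2}/\vr)$. For $g=\hat g+v$, equation 2.6 becomes
\[
(\partial_t^2+L_t)v=Bv+\mathcal Q+f,\qquad\mathcal Q=\mathcal A\cdot D^2v+\vr^{-1}\mathcal B\cdot(Dv,v/\vr).\tag*{6.2}
\]
The linear operator $B$ comes from the second fundamental form of $g_0$. It has coefficients $O(|t|^{-1}(\lambda/\vr)^\mu)$ in front of $Dv$ and $(\vr^{-1}+|t|^{-1})v$. The coefficients $\mathcal A$ and $\mathcal B$ are uniformly smooth functions of $(v,\vr Dv)$, and are $O(\e^{3/2})$ at zero. Moreover $\mathcal A$ is scalar and does not depend on $Dv$.

The term $f$ is the error of $\hat g$ in 2.6. We assume $f=O(\mathsf f\vr^{-3})$ after rescaling, for a constant $\mathsf f$. In $\{r\ge50|t|\}$ we cut off $f$ and the values of $\mathcal A$ and $\mathcal B$ at zero. This defines 6.2 on all of $X$, and does not affect the solution in $\{r\le20|t|\}$.

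Let $K=6d$, and let $K'\ge2K$ be an integer to be fixed in 6.5. Put
\[
v_j=\partial_t^jv,\qquad\kappa_j=\e^{\frac{11}{10}(j-K)_+}.
\]
At time $-1$, with norms over $\{r\le R\}$, define
\begin{align*}
\mathcal E_R&=\sum_{j\le K'}\kappa_j\|[v_j]_1\|,\tag*{6.3}\\
\cN_R&=\mathcal E_R+\sum_{j<K'}\kappa_{j+1}\|[v_j]_2\|+\sum_{j\le K'-2d}\kappa_{j+2d}\sup\vr^3[v_j]_2+\sum_{j\le K'}\kappa_j\|D^{j+1}v\|_{L^2(r\ge1/R)}.
\end{align*}
We write $\cN(t)$ for $\cN_{20}$ computed after rescaling at $t$.

\begin{state}{6.4 Lemma.}
If $R<R'$, $\e$ is small, and $\cN_{R'}\le\e^{9/4}$, then $\cN_R\le C(\mathcal E_{R'}+\mathsf f)$.
\end{state}

\begin{pf}{Proof:}
Differentiating 6.2 and using 2.4, we get
\begin{gather*}
v_{j+2}+L_tv_j=G_j+\partial_t^j(\mathcal Q+f),\tag{1}\\
|G_j|\le C(\lambda/\vr)^\mu\Bigl(\sum_{i\le j}[v_i]_1+\sum_{i<j}[v_i]_2\Bigr).
\end{gather*}
Suppose $j_0+j_1+\dots\le j$, with $j_0$ the largest term, and let $b\ge0$. Then
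\[
\kappa_{j+b}\le\kappa_{j_0+b}\prod_{i\ge1}\kappa_{j_i+2d}.
\]
This is clear if $j_i\le K-2d$ for all $i\ge1$. Otherwise $j_0>K-2d$ as well, and it follows from $K\ge4d$.

In each term of $\partial_t^j\mathcal Q$, bound all factors except the most differentiated one by the supremum in 6.3. Since $\vr\ge\e$, this gives $|\mathcal A|+\vr|D\mathcal A|\le C\e^{5/4}$ and
\[
\kappa_{j+b}|\partial_t^j\mathcal Q-\mathcal A\cdot D^2v_j|\le C\e^{5/4}\Bigl(\kappa_{j+b}\vr^{-1}[v_j]_1+\sum_{i<j}\kappa_{i+b}[v_i]_2\Bigr).\tag{2}
\]

Call a quantity \emph{controlled} if it is at most $C(\mathcal E_{R'}+\mathsf f)$. Suppose $\kappa_{j+b}\|[v_j]_1\|_{0,s,\nu+2}$ is controlled for all $j\le K'-b$. Apply 2.3 to (1), with a cutoff in $r$ and by induction on $j$. The term $\mathcal A\cdot\nabla^2v_j$ is absorbed. We find that $\kappa_{j+b+1}\|[v_j]_2\|_{0,s,\nu+2}$ is controlled for $j<K'-b$, on a slightly smaller set.

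By Sobolev embedding, the hypothesis now holds with $b+1$, $\max(\nu-1,1)$ and $\frac1s-\frac1{2d}$ in place of $b$, $\nu$ and $\frac1s$. We start from $b=0$, $s=2$, $\nu=\frac d2-2$. The first step controls the second term of $\cN_R$. After $d$ steps we have $\nu=1$ and $s>d$, and local Schauder estimates control the third term.

On $\{r\ge1/R'\}$ the geometry is uniformly smooth. There we use the equation and interior $H^2$ estimates to trade time derivatives for space derivatives, estimating products as in (2). This controls the last term.
\end{pf}

\begin{state}{6.5 Theorem (One step).}
For a suitable $K'$ there is $C$ as follows. Let $\Lambda\ge10$ and $A_0$ be given. Suppose that $\cN(-1)+\mathsf f\le A_0\e^{5/2}$, with $\e$ small depending on $\Lambda$ and $A_0$. Then $v$ extends as a solution of \emph{6.2} to $\{-1\le t\le-1/\Lambda,\ r\le18-2t\}$. With $\mathsf n=\cN(-1)+C_\Lambda\mathsf f$ we have, on this interval,
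\begin{gather*}
\cN(t)\le C_\Lambda\mathsf n,\qquad\sum_{j\le K}\|[v_j]_1\|_{L^2(r\le8)}\le C\mathsf n,\qquad\sum_{j<K}\|[v_j]_2\|_{L^2(r\le8)}\le C_\Lambda\mathsf n,\tag*{\rm(i)}\\
\cN(-1/\Lambda)\le C\Lambda^{-1}\cN(-1)+C_\Lambda\Bigl(\mathsf f+\sum_{j<K}\|[v_j]_1\|_{L^2(t=-1/\Lambda,\ r\le8)}\Bigr).\tag*{\rm(ii)}
\end{gather*}
\end{state}

\begin{pf}{Proof:}
Here $o(1)$ refers to $\e\to0$ with $\Lambda$ fixed, and $C$ does not depend on $\Lambda$.

The region $\{2\le r\le18-2t\}$ depends only on the data in $\{r\ge\frac12\}$. In its past, 6.2 is a small perturbation of the equation on the cone. Standard tame energy estimates give $\kappa_j\|D^{j+1}v\|\le C\mathsf n$ in this region.

On $\{r\le10\}$ we assume, by continuity, that the norm 6.3 is at most $\e^{9/4}$. We will bound it by $C_\Lambda\mathsf n$, which also gives existence. Let $w=\chi(r)v$, where $\chi=1$ for $r\le8$ and $\chi=0$ for $r\ge9$. Put
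\begin{gather*}
E_j=\|w_{j+1}\|^2+\langle L_tw_j,w_j\rangle,\qquad\ell_j=\|(\lambda/\vr)^\mu[w_j]_1\|,\\
M=\mathsf n+\sup_t\sum_{j\le K'}\kappa_jE_j^{1/2}.
\end{gather*}
By 2.1(c), $E_j^{1/2}$ is comparable to $\|[w_j]_1\|$. By 6.4, all the norms in 6.3 are at most $C_\Lambda M$.

\emph{Orders $j<K'$.} By 6.4(2), $\kappa_j\|\partial_t^j\mathcal Q\|\le C_\Lambda\e^{5/4-11/10}M=o(1)M$. To estimate the second derivatives in $G_j$, apply 2.3 with $s=2$ and $\nu=\frac d2-2-\mu$ to 6.4(1), at the orders $i<j$. We obtain
\[
\kappa_j\|(\partial_t^2+L_t)w_j\|\le C\mathsf n+C_\Lambda\sum_{i\le j}\kappa_i\ell_i+o(1)M.\tag{1}
\]
By 2.4 the same expression bounds $\kappa_j(E_j^{1/2})'$. We claim that
\[
\int\kappa_j^2\ell_j^2\,dt=o(1)M^2,\qquad j<K'.\tag{2}
\]

Divide the time interval into pieces $I$ of length $\e^{3/4}$. On each, freeze $L_t$ at the left endpoint, obtaining $L_I$. By (1) and the bound for $[w_j]_2$,
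\[
\kappa_j\|(\partial_t^2+L_I)w_j\|\le C_\Lambda(1+\e^{3/4-11/10})M.
\]
The integral of this over $I$ is $o(1)M$. So on $I$, $w_j$ is within $o(1)M/\kappa_j$, in energy norm, of the free solution with the same Cauchy data.

Apply 6.1 to this free solution, after rescaling lengths by $\lambda^{-1}$. Its second energy enters with the factor $\lambda^2$, and $\lambda\kappa_j/\kappa_{j+1}\le\e^{-1/10}$. Thus
\[
\int_I\kappa_j^2\ell_j^2\,dt\le\e^{3/4}\bigl(C\delta+C_{\delta,\Lambda}\,\e^{1/4-1/5}+o(1)\bigr)M^2.
\]
Summing over $I$ proves (2). Integrating (1) now gives
\[
\kappa_jE_j^{1/2}\le C\mathsf n+o(1)M,\qquad j<K'.\tag{3}
\]

\emph{The order $j=K'$.} Here no derivative can be lost, and we use the sign in 2.4 instead. Since $\kappa_j=\e^{11/10}\kappa_{j-1}$, the quantities $\|w_j/\vr\|$, $E_{j-1}^{1/2}$ and $\|[w_i]_2\|$ for $i\le j-2$ are all $o(1)M/\kappa_j$. With 6.4(2), and writing $\dot L=\partial_tL_t$, we get
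\[
(\partial_t^2+L_t-\mathcal A\cdot D^2)w_j=-j\dot Lw_{j-1}+Bw_j+\mathcal R,\qquad\kappa_j\|\mathcal R\|\le C\mathsf n+o(1)M.\tag{4}
\]
Write $\equiv$ for equality up to terms of size $o(1)M^2/\kappa_j^2$ and time derivatives of such terms.

Pair (4) with $2w_{j+1}$. The $\mathcal A$ term is $\equiv0$ after integration by parts, because $\mathcal A$ is scalar and $|D\mathcal A|\le C_\Lambda\e^{1/4}$. The $B$ term and the time derivative of the metric contribute at most $C_0E_j/|t|$, where $C_0$ does not depend on $j$. Integrating by parts in $t$ and then in space, and using 2.4,
\[
-2j\langle w_{j+1},\dot Lw_{j-1}\rangle\equiv2j\langle w_j,\dot Lw_j\rangle\equiv\frac{4j}{\mu|t|}\int\psi_\lambda(\nabla w_j,\nabla w_j)\le\frac{4j}{\mu|t|}\|\nabla w_j\|^2.
\]
Pairing (4) with $w_j/|t|$ gives $\|\nabla w_j\|^2/|t|\equiv E_j/(2|t|)$. By Gronwall's inequality,
\[
\kappa_{K'}E_{K'}^{1/2}\le\Lambda^{K'/\mu+C_0}\bigl(C\mathsf n+o(1)M\bigr).\tag{5}
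\]

From (3) and (5) we get $M\le C_\Lambda\mathsf n$. This closes the continuity argument and proves (i).

For $j\ge K$, rescaling at $-1/\Lambda$ multiplies $\kappa_jE_j^{1/2}$ by $\Lambda$ to the power
\[
\tfrac d2-1-j-\tfrac{11}{10}(j-K)(\tfrac1\mu-1).
\]
This is at most $-1$. For $j=K'$, its sum with $K'/\mu+C_0$ is
\[
\tfrac d2-1+C_0-\tfrac1{10}(K'-11K)(\tfrac1\mu-1).
\]
We fix $K'$ so that this is also at most $-1$. After rescaling, the terms of $\mathcal E_{40}$ with $j\ge K$ are then at most $C\Lambda^{-1}\mathsf n$. Lemma 6.4 gives (ii).
\end{pf}

\section{Proof of Theorem 3.1}

Put $\alpha=\frac52(\frac1\mu-1)$, so that $\e(t)^{5/2}=|t|^\alpha$ and $1-\mu<\alpha<\frac12$. Let
\[
\mathcal T=\operatorname{span}\{\Psi,\ t\Psi,\ dt^2,\ \gamma_0\}.
\]
These tensors solve the linearized reduced equations and the linearized gauge condition on the cone. Their degrees in $(t,r)$ are $-\mu$, $1-\mu$, $0$ and $0$, all less than $\alpha$.

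\begin{state}{7.1 Lemma.}
Let $\partial_t^2v+L_0v=0$ on $[-1,0)\times\{0<r\le8\}$, with $\|[v_j]_1\|\le1$ for all $t$ and all $j\le K$. Then there is $\Theta\in\mathcal T$ with
\[
|v-\Theta|\le C(t^2r^{-\mu}+|t|+r^{1/2}),\qquad r\le1.
\]
\end{state}

\begin{pf}{Proof:}
Estimate 2.3 holds on the cone. So the iteration in the proof of 6.4 gives $|v_j|\le C/r$ for $j\le4$. Hence $|L_0v_j|\le C/r$ for $j\le2$. By 2.1(d), each such $v_j$ is a bounded combination of $\Psi$, $dt^2$ and $\gamma_0$, plus an error at most $Cr^{1/2}$. The coefficients for $v_j$ are the $j$-th derivatives of those for $v$. Now apply Taylor's formula at $t=0$.
\end{pf}

The four modes in $\mathcal T$ come from symmetries. We remove them by choosing four parameters.

Take $\bar g$ and $(\gamma_*,k_*)$ from \S5, with $l=K'+2$, and let $m=K'+3$. Choose $\eta=\eta(t_0)$ so small that the bound in 5.2 holds for all $\eta$-close vacuum data. Fix such data, and rescale at $t_0$.

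For $b\in\R^4$ with $|b|\le1$, compose the following operations:
\begin{enumerate}
\item translate $t$ by $\e^{5/2-\mu}b_1$;
\item dilate $(t,r)$ by $\exp(\e^{5/2-\mu}b_2)$, and divide the metric by the square of this factor;
\item dilate $t$ by $\exp(\e^{5/2}b_3)$;
\item dilate $r$ by $\exp(\e^{5/2}b_4)$.
\end{enumerate}
Apply this both to $\bar g$, obtaining $\bar g^b$, and to the Cauchy data. Geometrically the data change only by a constant factor. They now lie on a slice $t=-1+o(1)$. By 2.4 and 2.5,
\[
\bar g^b-\bar g=O(\e^{5/2}\vr^{-\mu}),\qquad\e^{-5/2}(\bar g^b-\bar g)\to\Theta_b\quad\text{as }t_0\to0,
\]
where $b\mapsto\Theta_b$ is a linear isomorphism from $\R^4$ to $\mathcal T$.

Let $\chi(t)$ equal $1$ for $t\le-\frac34$ and $0$ for $t\ge-\frac12$. Put $\hat g=\chi\bar g^b+(1-\chi)\bar g$, and let $\hat\nabla$ be the same combination of the two Levi-Civita connections. Let $g=\hat g+v^b$ solve 2.6 with the transformed data.

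Then $v^b$ satisfies 6.2, and $\cN\le C\e^{3\mu}$ initially. We can take $\mathsf f=C\e^{5/2}$, and $\mathsf f=C\e^{3\mu}$ after time $t_0/2$. Note that $3\mu>\frac52$. By 6.5 there is $A_0$, independent of $t_0$, such that $\cN(t)\le\frac12A_0\e(t)^{5/2}$ up to time $t_0/4$ for all $|b|\le1$.

Let $t_0\to0$, with $b$ converging. By 6.5(i), $\e^{-5/2}v^b$ has a subsequential limit $v$, defined for all $-1\le t<0$. Since $\Theta_b$ satisfies the linearized gauge condition, $v+\chi\Theta_b$ solves $(\partial_t^2+L_0)h=0$. It has the Cauchy data of $\Theta_b$. By uniqueness in the energy class,
\[
\e^{-5/2}v^b\to(1-\chi)\Theta_b.\tag*{7.2}
\]

Define $\pi(b,t)\in\mathcal T$ as follows. Rescale at $t$, and project $(v^b,\partial_tv^b)$ orthogonally in $L^2(1\le r\le2)$ onto the Cauchy data of $\mathcal T$. Let $\mathcal U$ be the set of pairs $(b,t_1)$, with $|b|<1$ and $t_0/4\le t_1<0$, such that $v^b$ exists in $\{r\le20|t|\}$ up to time $t_1$ and satisfies $\cN(t)<A_0\e(t)^{5/2}$ there. By Cauchy stability and 6.5, $\mathcal U$ is relatively open, and $v^b$ and $\pi$ are defined and continuous on its closure in $\{t_1<0\}$.

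\begin{state}{7.3 Lemma.}
If $|t_0|$ is small, every zero of $\pi$ in the closure of $\mathcal U$ lies in $\mathcal U$.
\end{state}

\begin{pf}{Proof:}
Consider a sequence of counterexamples $(b,t_1)$ with $t_0\to0$. We use the following observation twice. Rescale at times $t_*\le t_1$, and suppose that $\e(t_*)^{-5/2}v^b$ has a limit which equals $\Theta\in\mathcal T$ from the limit of the rescaled time $t_0/4$ onward. Then $\Theta=0$.

Indeed, if $t_1/t_*$ has a positive limit, this follows from $\pi(b,t_1)=0$. If $t_1/t_*\to0$, then $|\Theta|\le C|t|^\alpha$ on $\{|t|\le r\le2|t|\}$ as $t\to0$. This also forces $\Theta=0$.

With $t_*=t_0$, the observation and 7.2 give $b\to0$. So there must be times $t_*\le t_1$ with $\cN(t_*)=A_0\e(t_*)^{5/2}$. Now $\mathsf f=o(\e^{5/2})$ throughout, so 6.5(i) gives $t_*/t_0\to0$.

Rescale at $t_*$, divide by $\e(t_*)^{5/2}$, and pass to a limit $v$ on $\{t<0,\ r\le20|t|\}$. For each $s\ge1$ we have $\cN(-s)\le A_0s^\alpha\e(t_*)^{5/2}$. Apply 6.5(i) starting from time $-s$, and then 7.1. On any fixed compact subset of $\{r>0\}$, $v$ is within $Cs^{\alpha-1/2}$ of $\mathcal T$. Letting $s\to\infty$ gives $v\in\mathcal T$. By the observation, $v=0$.

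Finally apply 6.5(ii) starting from the time $\Lambda t_*$. The normalized solution tends to zero on the whole region of 6.5, by uniqueness. The bound for $[v_j]_2$ in 6.5(i) gives compactness and rules out concentration at $r=0$. So the sum in (ii) is $o(\e(t_*)^{5/2})$. We obtain
\[
A_0\le C\Lambda^{\alpha-1}A_0+o(1),
\]
which is false for large $\Lambda$.
\end{pf}

\begin{pf}{Completion of the proof of Theorem 3.1:}
Fix $t_0$ small. At $t_1=t_0/4$ the slice of $\mathcal U$ is the whole ball $|b|<1$. By 7.2, $\pi(\cdot,t_0/4)$ has Brouwer degree $\pm1$ there. By 7.3 the degree on the slices of $\mathcal U$ does not depend on $t_1$. So every slice is nonempty.

Take a point $b$ from each slice, let $t_1\to0$, and pass to a convergent subsequence. For the limiting $b$, the solution exists for all $t<0$ in $\{r\le20|t|\}$, and
\[
\cN(t)\le A_0\,\e(t)^{5/2}.
\]
It has $W=0$, so it is a vacuum development of a constant multiple of the given data.

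The supremum in 6.3 gives 3.1$(\ddag)$ for $i\le2$, because $\vr\ge\e$ after rescaling. The last term in 6.3 and Sobolev embedding give it for $i\le5d$ on $\{r\ge|t|\}$. This proves 3.1, and with it Theorem 1.1.
\end{pf}

\end{document}
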